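# The conjectures of Matumoto and Gyoja on scalar generalized Verma modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the homomorphisms between scalar generalized Verma modules for every complex semisimple Lie algebra, every parabolic subalgebra and every infinitesimal character. They are compositions of elementary homomorphisms, as Matumoto conjectured. We also determine the Bernstein–Sato ideals of the semi-invariants of an arbitrary parabolic subgroup, and deduce Gyoja's conjectural simplicity criterion. Both proofs use Kashiwara's twisted differential operator attached to the Cartan product.

## 1. Introduction

Let $G$ be a connected, simply connected, complex semisimple group. Let $P$ be a proper parabolic subgroup with nilradical $\mathfrak u$ and Levi subgroup $L$ containing a maximal torus $T$. Write $\Phi_L$ and $W_L$ for the roots and Weyl group of $L$, and $\Phi_P$ for the roots of $\mathfrak u$. Fix a positive system $\Phi_L^+\cup\Phi_P$, with half-sum $\rho=\rho_L+\rho_P$.

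Let $\mathfrak a^*\subset\mathfrak t^*$ be the orthogonal complement of $\Phi_L$. It contains the character lattice $\Lambda$ of $L$, whose dominant part is denoted $\Lambda^+$. The *scalar generalized Verma modules* are
$$M(\lambda)=U(\mathfrak g)\otimes_{U(\mathfrak p)}\mathbb C_\lambda,\qquad M_P[\nu]=M(\nu-\rho_P)\qquad(\lambda,\nu\in\mathfrak a^*).$$
Put
$$d(y)=\prod_{\beta\in\Phi_L^+}\frac{\langle y,\beta^\vee\rangle}{\langle\rho_L,\beta^\vee\rangle},\qquad n_\alpha=\langle\nu+\rho_L,\alpha^\vee\rangle,\qquad \Psi(\nu)=\{\alpha\in\Phi_P:n_\alpha\in\mathbb Z_{>0}\}.$$

### 1.1 Homomorphisms

Classifying the homomorphisms $M_P[\nu']\to M_P[\nu]$ amounts to classifying the invariant differential operators between homogeneous line bundles, with arbitrary complex twists, on $G/P$.

A *wall* is a hyperplane $H=\mathfrak a^*\cap\alpha^\perp$ with $\alpha\in\Phi_P$. Let $\sigma_H$ be the orthogonal reflection of $\mathfrak a^*$ in $H$. The roots orthogonal to $H$ define a Levi subgroup $G_H$, in which $P\cap G_H$ is a maximal parabolic subgroup. Call $\nu\to\sigma_H\nu$ an *elementary step* if $\sigma_H\nu\ne\nu$ and there is an embedding of $\mathfrak g_H$-modules
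$$M_{P\cap G_H}[\sigma_H\nu]\subset M_{P\cap G_H}[\nu].$$

Matumoto [M1] showed that an elementary step gives an embedding $M_P[\sigma_H\nu]\subset M_P[\nu]$, called an *elementary homomorphism*. He conjectured that all nontrivial homomorphisms are compositions of these [M2, Conjecture A].

The best previous results known to me cover the following cases:

- Borel subgroups, by Verma and Bernstein–Gelfand–Gelfand [BGG];
- Hermitian symmetric parabolics [Bo], and then all maximal parabolics [M1];
- regular integral infinitesimal character, for "strictly normal" parabolics, "normal" parabolics of exceptional algebras, and some further families [M2];
- all parabolics of $\mathfrak{gl}_n$ [M3].

**Theorem A.** *Let $G$, $P$ and $\nu,\nu'\in\mathfrak a^*$ be arbitrary.*

1. *$\operatorname{Hom}_{\mathfrak g}(M_P[\nu'],M_P[\nu])\neq0$ if and only if $\nu'$ is obtained from $\nu$ by a finite, possibly empty, sequence of elementary steps. Every nonzero homomorphism is, up to a scalar, a composition of elementary homomorphisms.*
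2. *$\nu\to\sigma_H\nu$ is an elementary step if and only if*
$$\sum_{\alpha\in\Psi(\nu),\ \alpha\perp H}n_\alpha\,(\alpha,\rho_P)\,d(\rho_L-n_\alpha\alpha)\neq0 .$$

Part 1 is Matumoto's conjecture. Part 2 is a uniform replacement for the case-by-case classification in [M1], which we do not use.

### 1.2 $b$-functions

For $\mu\in\Lambda^+$, let $V_\mu$ be the simple module with highest weight vector $v_\mu$. Let $f^\mu(g)$ be the coefficient of $v_\mu$ in $gv_\mu$. Let $R=\mathbb C[\mathfrak a^*]$, let $\mathbf s=\sum s_i\varpi_i$ be the tautological weight, and put $f^{\mathbf s}=\prod(f^{\varpi_i})^{s_i}$. The Bernstein–Sato ideal is
$$B_\mu=\{b\in R:\ b\,f^{\mathbf s}\in(\mathcal D(G)\otimes R)\,f^{\mathbf s+\mu}\}.$$
If $P$ is maximal, with fundamental weight $\varpi$, then $B_\varpi$ is generated by the Bernstein–Sato polynomial $b(s)$ of the Schubert divisor in $G/P$.

Gyoja [G2] conjectured that these $b$-functions govern the simplicity of $M(\lambda)$. For maximal $P$, the conjecture says that $M(s\varpi)$ is simple exactly when $b(s-i)\ne0$ for all integers $i\geq1$.

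Kashiwara [Ka] treated Borel subgroups. Gyoja [G1, G2] proved a criterion under hypotheses that include antidominance, and developed methods to compute examples. The case of abelian $\mathfrak u$ is due to Suga, Gyoja and Wachi; see Kamita [Km], who also constructed elements of $B_\mu$ in general. Marastoni [Ma] proved a microlocal version of the conjecture. Hsu [Hs] has explicit functional equations for maximal $P$ outside types $E$ and $F$.

Define
$$j(\lambda)=\sum_{\alpha\in\Psi(\lambda+\rho_P)}d(\rho_L-n_\alpha\alpha),\qquad n_\alpha=\langle\lambda+\rho,\alpha^\vee\rangle .$$

**Theorem B.** *For all $G$, $P$ and $\mu\in\Lambda^+$, the ideal $B_\mu$ is principal. Its generator $b_\mu$ is a product of affine-linear forms, determined up to a scalar by*
$$\operatorname{mult}_\lambda b_\mu=j(\lambda+\mu)-j(\lambda)\qquad(\lambda\in\mathfrak a^*).$$
*The module $M(\lambda)$ is simple if and only if $b_\mu(\lambda-\mu)\neq0$ for all $\mu\in\Lambda^+$.*

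*For maximal $P$, the number of nonzero proper terms in the Jantzen filtration of $M(s\varpi)$ is $\sum_{i\ge1}\operatorname{mult}_{s-i}b$. In particular, Gyoja's conjecture holds.*

### 1.3 Method

The starting point is Scher's use [S] of Kashiwara's operator. This operator generates a rank-one module of twisted differential operators. Multiplicity one identifies it with a multiple of the adjoint of the Cartan product, and the multiple can then be found one hyperplane at a time. Comparing this adjoint with the Jantzen filtration gives Theorem B.

For Theorem A we study the whole bimodule of twisted differential operators between two line bundles. For maximal $P$, Kashiwara's operator completes the proof of a dichotomy for socles (Proposition 4.5). The dichotomy controls what happens when a general $P$ crosses a wall. The wall-crossing argument is modelled on Enright's completion functors, and the dichotomy is suggested by Namikawa's distinction between small and divisorial contractions. Neither theory is needed below.

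## 2. Preliminaries

### 2.1 Small modules

Let $U^-=U(\mathfrak u^-)$, an Ore domain. Call a $\mathfrak g$-module *small* if it is torsion over $U^-$. Smallness is preserved by subquotients, sums and extensions. It is also preserved by tensoring with a finite-dimensional module $V$, since $V$ has a $\mathfrak u^-$-stable flag with trivial quotients.

A scalar generalized Verma module $M$ is free of rank one over $U^-$. Hence every proper quotient of $M$ is small, and $M$ has a unique simple submodule $S$, which is its only non-small composition factor. By adjunction, $V\otimes S$ has no nonzero small quotient.

Let $S'\subset M'$ be another such pair. A map $V\otimes M'\to M$ therefore sends $V\otimes S'$ into $S$. If it kills $V\otimes S'$, its image is small, so it is zero.

Let $\mathcal L(X',X)$ be the $U(\mathfrak g)$-bimodule of $\operatorname{ad}\mathfrak g$-finite linear maps $X'\to X$. Since $\operatorname{Hom}_{\mathfrak g}(V,\mathcal L(X',X))=\operatorname{Hom}_{\mathfrak g}(V\otimes X',X)$, restriction gives an injection of bimodules
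$$\mathcal L(M',M)\hookrightarrow\mathcal L(S',S).\tag{2.1}$$
In particular, nonzero maps $M'\to M$ are injective and unique up to a scalar, as Lepowsky first proved.

Let $\Delta(y)$ be the Verma module of highest weight $y-\rho$. If $X$ lies in the parabolic category $\mathcal O^{\mathfrak p}$ and $\operatorname{ch}X=\sum a_y\operatorname{ch}\Delta(y)$, then
$$\operatorname{rank}_{U^-}X=|W_L|^{-1}\sum a_y\,d(y).\tag{2.2}$$
Indeed, both sides are additive, and they agree on generalized Verma modules by Weyl's formulas. We write $X^\vee$ for the usual duality in category $\mathcal O$, which fixes simple modules.

### 2.2 The Jantzen filtration

Let $A=\mathbb C[z]_{(z)}$, and let $M_A$ be the deformation of $M=M(\lambda)$ with highest weight $\lambda+z\rho_P$. Using its normalized contravariant form, put
$$M_A^i=\{y:\langle y,M_A\rangle\subset z^iA\}.$$
Let $M^i$ be the image of $M_A^i$ in $M$.

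We use the following results of Jantzen [J]. The submodule $M^1$ is the radical of $M$, each $M^i/M^{i+1}$ is self-dual, and $M^i=0$ for large $i$. His determinant formula gives
$$\sum_{i\ge1}\operatorname{ch}M^i=\sum_{\alpha\in\Psi(\lambda+\rho_P)}\ \sum_{w\in W_L}\operatorname{sgn}(w)\operatorname{ch}\Delta(ws_\alpha(\lambda+\rho)).\tag{2.3}$$

Every nonzero $M^i$ has rank one, and $d$ is invariant under translation by $\mathfrak a^*$. Applying (2.2) to (2.3) yields
$$j(\lambda)=\max\{i:M^i\ne0\}.\tag{2.4}$$
The last term $M^{j(\lambda)}$ is self-dual, so it has $S$ as a quotient. Its proper quotients are small, so $M^{j(\lambda)}=S$.

The $z$-adic filtration of $M_A/M_A^n$ has quotients $M/M^n,\dots,M/M^1$. Consequently
$$M_A/M_A^n\text{ is small}\iff n\le j(\lambda).\tag{2.5}$$

## 3. Kashiwara's operator and the proof of Theorem B

### 3.1 The operator

This subsection follows [Ka, Km, S]. Let $V=V_\mu$. Let $\mathbf M,\mathbf M'$ be the scalar generalized Verma modules over $R$ with highest weights $\mathbf s,\mathbf s+\mu$ and generators $m,m'$. Define
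$$\iota:\mathbf M'\to V\otimes\mathbf M,\qquad m'\mapsto v_\mu\otimes m.$$

The module $V\otimes\mathbf M$ is filtered by modules induced from the simple $L$-constituents of $V$, and the bottom term is $\iota\mathbf M'$. For a constituent of highest weight $\xi$, the Casimir element $\Omega$ acts on the corresponding quotient by $c_\xi=|\mathbf s+\xi+\rho|^2-|\rho|^2$. If $\xi\ne\mu$, then $c_\mu-c_\xi$ is affine-linear, with derivative $2(\rho_P,\mu-\xi)>0$ in the direction $\rho_P$.

Take products over the constituents with $\xi\neq\mu$. The operator $\prod(\Omega-c_\xi)$ maps $V\otimes\mathbf M$ into $\iota\mathbf M'$, and acts on the latter by $\prod(c_\mu-c_\xi)$. Hence composition with $\iota$ embeds
$$\operatorname{Hom}_{\mathfrak g,R}(V\otimes\mathbf M,\mathbf M')$$
in $R$, as an ideal containing this product.

This Hom module is the space of $\mathfrak p$-singular vectors of weight $\mathbf s$ in $V^*\otimes\mathbf M'$. It is thus the kernel of a map between finite free $R$-modules. So it is reflexive of rank one, and therefore free. Let $Q$ be a generator, and define $b_\mu$ by
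$$Q\circ\iota=b_\mu .$$
Then $b_\mu$ is a product of affine-linear forms whose zero sets are transverse to $\rho_P$. The coordinates of $Q$ have no common factor, so the specialization $Q(\lambda)$ is nonzero outside a set of codimension at least two.

**Lemma 3.1.** $b_\mu\in B_\mu$.

*Proof.* Let $\mathfrak g$ act on functions by left-invariant vector fields. Choose a basis $v_0=v_\mu,v_1,\dots$ of $V$, and write $Q(v_i\otimes m)=u_im'$ with $u_i\in U(\mathfrak g)\otimes R$ and $u_0=b_\mu$. We claim that
$$F(g):=\sum_i\langle v_i^*,g^{-1}v_\mu\rangle\,(u_if^{\mathbf s+\mu})(g)$$
equals $b_\mu f^{\mathbf s}$. It suffices to check this for $\mathbf s=\lambda\in\Lambda^+$.

The function $F$ is the image of the singular vector $\sum v_i^*\otimes u_im'$ under a $\mathfrak g$-map. Hence $F(gp)=\lambda(p)F(g)$ for $p\in P$. Also $F(ag)=\lambda(a)F(g)$ for $a\in T$. So the restriction of $F$ to $\exp\mathfrak u^-$ is invariant under $T$-conjugation, and is constant. Thus $F=F(1)f^\lambda=b_\mu(\lambda)f^\lambda$. ∎

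### 3.2 Two inequalities

Fix $\lambda$ and specialize $\mathbf s$ to $\lambda+z\rho_P$. Put $j=j(\lambda)$ and $j'=j(\lambda+\mu)$. For $b\in R$, write $\operatorname{ord}b$ for the order of $b(\lambda+z\rho_P)$ at $z=0$.

**Lemma 3.2.** *If $Q(\lambda)\ne0$, then $\operatorname{ord}b_\mu\le j'-j$.*

*Proof.* Give $V\otimes M_A$ the product contravariant form, normalized so that $\iota$ is an isometry. Over $\mathbb C(z)$, the kernel of $Q$ and the image of $\iota$ are complementary. They are orthogonal, because their Casimir eigenvalues differ. Hence
$$\langle Qy,y'\rangle=b_\mu\,\langle y,\iota y'\rangle\qquad(y\in V\otimes M_A,\ y'\in M_A').$$
With $e=\operatorname{ord}b_\mu$, it follows that $Q(\lambda)$ maps $V\otimes M^j$ into $(M')^{j+e}$. This restriction is nonzero by (2.1). So $j+e\le j'$ by (2.4). ∎

**Lemma 3.3.** *Every $b\in B_\mu$ satisfies $\operatorname{ord}b\ge j'-j$.*

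*Proof.* Let $\mathcal F=(\mathbb C[P^-P]\otimes A)f^{\mathbf s}$, where $P^-P\subset G$ is the open set on which no $f^{\varpi_i}$ with $\varpi_i\in\Lambda^+$ vanishes. There are $\mathfrak g$-maps
$$\varphi:M_A\to\mathcal F,\quad m\mapsto f^{\mathbf s},\qquad\qquad\varphi':M_A'\to\mathcal F,\quad m'\mapsto f^{\mathbf s+\mu}.$$

Elements of $\varphi(M_A)$ are left invariant under $\exp\mathfrak u^-$. So, for $u\in U(\mathfrak g)$, the value $(u\varphi(y))(1)$ is the coefficient of $m$ in $uy$. An element of $\mathcal F$ is divisible by $z^n$ exactly when all its derivatives at $1$ are. Therefore $\varphi^{-1}(z^n\mathcal F)=M_A^n$, and likewise for $\varphi'$.

By (2.5), the image of $\varphi'(M_A')$ in $\mathcal F/z^{j'}\mathcal F$ is small. Now $\mathcal D(G)=\mathbb C[G]\cdot U(\mathfrak g)$, and $\mathbb C[G]$ is a sum of finite-dimensional modules. Hence the image of
$$(\mathcal D(G)\otimes A)f^{\mathbf s+\mu}=\mathbb C[G]\cdot\varphi'(M'_A)$$
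is small too.

Put $e=\operatorname{ord}b$; we may assume $e<j'$. The small module just obtained contains the image of $z^e\varphi(M_A)$, which is isomorphic to $M_A/M_A^{j'-e}$. By (2.5), $j'-e\le j$. ∎

### 3.3 Proof of Theorem B

For an affine hyperplane $\Pi\subset\mathfrak a^*$, let $j(\Pi)$ be the sum of $d(\rho_L-n\alpha)$ over the pairs $(\alpha,n)\in\Phi_P\times\mathbb Z_{>0}$ such that
$$\Pi=\{\lambda:\langle\lambda+\rho,\alpha^\vee\rangle=n\}.$$
Then $j(\lambda)=\sum_{\Pi\ni\lambda}j(\Pi)$.

Suppose $\Pi$ is transverse to $\rho_P$, and let $0\ne b\in B_\mu$. Applying Lemmas 3.1–3.3 at a very general point of $\Pi$ gives
$$\operatorname{ord}_\Pi b\ \ge\ j(\Pi+\mu)-j(\Pi)=\operatorname{ord}_\Pi b_\mu .$$
For all other $\Pi$, the last two expressions are zero. Thus $b_\mu$ divides $b$. Summing over $\Pi\ni\lambda$ gives the multiplicity formula.

By (2.4), $j\geq0$, and $M(\lambda)$ is simple exactly when $j(\lambda)=0$. Moreover $j(\lambda-\mu)=0$ for sufficiently dominant $\mu$, since the defining sum is then empty. The remaining assertions follow from
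$$\operatorname{mult}_{\lambda-\mu}b_\mu=j(\lambda)-j(\lambda-\mu),$$
by telescoping in the maximal case. ∎

**Example.** For the Heisenberg parabolic of $G_2$ and $\lambda=s\varpi$, the pairs $(n_\alpha,d(\rho_L-n_\alpha\alpha))$ are
$$(s+1,\,3s+4),\quad(s+2,\,-3s-5),\quad(2s+3,\,1),\quad(3s+4,\,3s+5),\quad(3s+5,\,-3s-4).$$
Theorem B gives $b(s)=(s+1)(s+\frac43)(s+\frac32)(s+\frac53)$.

## 4. Maximal parabolics

In this section $P$ is maximal, with fundamental weight $\varpi$. Write
$$M[t]=M_P[t\varpi],\qquad M^-[t]=M_{P^-}[t\varpi].$$
Let $S[t]$ be the socle of $M[t]$, and put $K[t]=M[t]/S[t]$. Set $x_t=t\varpi+\rho_L$ and $h(y)=(y,\varpi)/(\varpi,\varpi)$.

Let $y-\rho$ be the highest weight of $S[t]$, and put $r(t)=t-h(y)\in\mathbb Q_{\geq0}$.

**Lemma 4.1.** *$M[t]$ is simple unless $t$ is real and positive. For $t>0$ we have $r(t)\le2t$, with equality exactly when $S[t]\cong M[-t]$.*

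*Proof.* Write $y=(t-r)\varpi+\rho_L+\xi$, where $r=r(t)$ and $\xi$ is a dominant integral weight of $[\mathfrak l,\mathfrak l]$. Equality of Casimir eigenvalues gives
$$r(2t-r)|\varpi|^2=|\xi|^2+2(\xi,\rho_L)\ge0.$$
The right side vanishes only for $\xi=0$. Also, $M[t]$ is simple exactly when $r=0$. Both assertions follow. ∎

### 4.1 Twisted differential operators

Let $Y=G/P^-$, with base point $o$. Let $\mathcal O[t]$ be the formal power of a line bundle whose fibre at $o$ has weight $t\varpi-\rho_P$. Thus $\mathcal O[t]\otimes\mathcal O[-t]$ is the canonical bundle.

For $t-t'\in\mathbb Z$, the differential operators from $\mathcal O[t']$ to $\mathcal O[t]$ form a $G$-equivariant sheaf. Let $D_{t',t}$ be its bimodule of global sections. The next lemma is a two-parameter form of a familiar fact; compare [BB]. As usual, $w_0$ is the longest element of the Weyl group.

**Lemma 4.2.** *There are bimodule isomorphisms, compatible with composition, from $D_{t',t}$ to each of the following:*

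1. $\mathcal L(M^-[t'],M^-[t])$;
2. $\mathcal L(M[t']^\vee,M[t]^\vee)$;
3. $\mathcal L(M[-t'],M[-t])$, *provided $w_0\varpi=-\varpi$.*

*Proof.* For $y\in Y$, let $\delta_y[t]$ be the module of delta-sections of $\mathcal O[t]$ supported at $y$. It is induced from a line $\ell_y[t]$ over the stabilizer $\mathfrak p_y$. The fibre at $y$ of the sheaf of operators, for its right $\mathcal O_Y$-structure, is $\operatorname{Hom}(\ell_y[t'],\delta_y[t])$. Frobenius reciprocity gives
$$\operatorname{Hom}_G(V,D_{t',t})=\operatorname{Hom}_{\mathfrak p_y}(V\otimes\ell_y[t'],\delta_y[t])=\operatorname{Hom}_{\mathfrak g}(V\otimes\delta_y[t'],\delta_y[t]).$$
So the action map $D_{t',t}\to\mathcal L(\delta_y[t'],\delta_y[t])$ is an isomorphism.

We have $\delta_o[t]=M^-[t]$, which proves (1). If $w_0\varpi=-\varpi$, the point $w_0o$ has stabilizer $P$ and $\delta_{w_0o}[t]=M[-t]$, which proves (3).

The residue pairing identifies the sections of $\mathcal O[t]$ on the open cell $Po$ with the graded contragredient of $\delta_o[-t]$. This module is $M[t]^\vee$. Transposition identifies $D_{t',t}$ with $D_{-t,-t'}$, compatibly with the pairing. So (1) implies that the action on sections over $Po$ gives (2). ∎

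**Lemma 4.3.** *Suppose that $w_0\varpi=-\varpi$ and that $\mathbb C[\mathfrak u]$ contains a nonconstant $P$-semi-invariant. Then every algebra automorphism $\tau$ of $D=D_{0,0}$ that fixes the image of $U(\mathfrak g)$ pointwise is the identity.*

*Proof.* Here $Y\cong G/P$. Let $Z=T^*Y=G\times^P\mathfrak u\subset G/P\times\mathfrak g$. We use three standard facts:

- The order filtration $F_\bullet$ satisfies $\operatorname{gr}D=\mathbb C[Z]$ [BB].
- $P$ has a dense orbit in $\mathfrak u$ [R].
- The moment map $Z\to\mathfrak g$ is proper and generically finite onto its image [R].

Thus $\mathbb C[Z]$ is a domain, is finite over $S(\mathfrak g)$, and has fraction field $\mathbb C(Z)$.

*Step 1: $\tau$ preserves the filtration.* Finiteness gives elements $a_i\in D$ and integers $n_i$ with $F_n=\sum U_{n-n_i}(\mathfrak g)a_i$ for all $n$. Hence $\tau F_n\subset F_{n+c}$ for some constant $c$. Apply this to powers of an element. Since $\operatorname{gr}D$ is a domain, we get $\tau F_n\subset F_n$. The same holds for $\tau^{-1}$.

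So $\operatorname{gr}\tau$ is a Poisson automorphism. It defines a $G$-equivariant birational symplectic map $\gamma:Z\dashrightarrow Z$ commuting with the moment map.

*Step 2: $\gamma$ preserves a divisor.* Let $\theta\in\mathbb C[\mathfrak u]$ be an irreducible semi-invariant, of weight $-m\varpi$ with $m>0$. If $\theta'$ is another, of weight $-m'\varpi$, then $\theta^{m'}/\theta'^{\,m}$ is $P$-invariant and hence constant. So $E=G\times^P\{\theta=0\}$ is the only $G$-stable prime divisor in $Z$.

By the valuative criterion for the proper moment map, $\gamma$ is defined at the generic point of $E$. It preserves the symplectic volume form, so it is étale wherever it is defined. It therefore maps $E$ dominantly to a $G$-stable prime divisor, which must be $E$.

*Step 3: $\gamma$ is the identity.* Equivariant morphisms $Z\to V_{m\varpi}$ that vanish on $E$ correspond to $P$-invariants in $\theta\,\mathbb C[\mathfrak u]\otimes V_{m\varpi}$. The zero weight space of this module is spanned by $\theta\otimes v_{m\varpi}$. So every such morphism is a multiple of
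$$\Theta[g,x]=\theta(x)\,gv_{m\varpi}.$$
The coordinates of $\Theta\circ\gamma$ are regular, and they vanish on $E$ by Step 2. Hence $\Theta\circ\gamma$ is a nonzero multiple of $\Theta$. Projectivizing shows that $\gamma$ commutes with $Z\to G/P$. Since it also commutes with $Z\to\mathfrak g$, it is the identity.

*Step 4: $\tau$ is the identity.* Otherwise, let $q\geq1$ be maximal such that $(\tau-1)F_n\subset F_{n-q}$ for all $n$. Then $\tau-1$ induces a nonzero derivation of $\mathbb C[Z]$ that kills the image of $S(\mathfrak g)$. This is impossible for a finite extension of domains in characteristic zero. ∎

**Lemma 4.4.** *Under the hypotheses of Lemma 4.3, $S[n]\cong M[-n]$ for all integers $n\ge1$.*

For self-opposite $P$ with birational moment map, this conclusion is due to Matumoto; see [M1, §2.2].

*Proof.* Let $V=V_{n\varpi}$. Specialize the maps of §3.1 to
$$\iota:M[0]\to V\otimes M[-n],\qquad Q:V\otimes M[-n]\to M[0].$$
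Both are nonzero; for $Q$, this holds because $\dim\mathfrak a^*=1$. Since $M[-n]$ is simple, their adjoints compose to an endomorphism
$$\varepsilon:\ V^*\otimes M[0]\twoheadrightarrow M[-n]\hookrightarrow V^*\otimes M[0]$$
with image isomorphic to $M[-n]$.

The modules $M[0]$ and $M[-n]$ are simple, so we may identify them with their duals. Pass from description (2) to description (3) in Lemma 4.2. On $\mathcal L(M[0],M[0])\cong D_{0,0}$, this gives an automorphism $\tau$ that fixes the image of $U(\mathfrak g)$. It converts the two factors of $\varepsilon$ into $\mathfrak g$-maps
$$V^*\otimes M[0]\to M[n]\to V^*\otimes M[0]$$
with composite $(1\otimes\tau)(\varepsilon)$.

By Lemma 4.3, this composite is $\varepsilon$. Thus $M[-n]$ is a subquotient of $M[n]$. It is not small, so it is $S[n]$. ∎

### 4.2 The dichotomy

Let $N\subset M[t]$ be a nonzero submodule. For the PBW filtration, $\operatorname{gr}N$ is a $P$-stable ideal of $S(\mathfrak g/\mathfrak p)=\mathbb C[\mathfrak u]$. Its greatest common divisor $\theta_N$ is a semi-invariant, of weight $-k(N)\varpi$ with $k(N)\in\mathbb Z_{\ge0}$. Put $k(t)=k(S[t])$. Then
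$$0\le k(N)\le k(t)\le r(t).\tag{4.1}$$
Moreover, $k(t)=0$ exactly when the support of $\operatorname{gr}K[t]$ has codimension at least two in $\mathfrak u$.

We can read $k(N)$ from characters. For $X\in\mathcal O^{\mathfrak p}$, write
$$\sum_\xi\dim X_\xi\;z^{h(\xi+\rho)}=\frac{p_X(z)}{\prod_{\alpha\in\Phi_P}(1-z^{-h(\alpha)})},\qquad c(X)=p_X'(1).$$
The generalized Verma module of highest weight $y-\rho$ has numerator $d(y)z^{h(y)}$. So, in the notation of (2.2),
$$c(X)=|W_L|^{-1}\sum a_y\,d(y)h(y).\tag{4.2}$$

The module $(\theta_N)/\operatorname{gr}N$ has support of codimension at least two. Its Hilbert series therefore has a pole of order at most $\dim\mathfrak u-2$ at $z=1$. Hence
$$p_{M[t]/N}(z)=z^t(1-z^{-k(N)})+O((z-1)^2),\qquad c(M[t]/N)=k(N).\tag{4.3}$$

**Proposition 4.5.** *Each class in $\mathbb C/\mathbb Z$ is of exactly one of the following types.*

- **Type I:** *$k(t)=0$ for every $t$ in the class.*
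- **Type II:** *the class lies in $\frac12\mathbb Z$, and $S[t]\cong M[-|t|]$ for every $t$ in the class.*

*Proof.* In type II, (4.3) gives $k(t)=2t$ for $t>0$, so the types are exclusive. Nonreal classes are of type I by Lemma 4.1. Consider a real class, and choose $t_0>0$ in it so large that $x_{t_0}$ is strictly dominant.

*Step 1: $k$ is linear.* Let $W'$ be the integral Weyl group of $x_{t_0}$. We use translation functors [Hu, Ch. 7]. If $x$ is dominant and $x-x_{t_0}$ is integral, translation from $x_{t_0}$ to $x$ is exact and sends $\Delta(wx_{t_0})$ to $\Delta(wx)$ for $w\in W'$. If $x$ is regular, it is an equivalence of blocks.

Write
$$\operatorname{ch}K[t_0]=\sum_{w\in W'}a_w\operatorname{ch}\Delta(wx_{t_0}).$$
Let $\beta$ be a simple root of $L$. The weight $x=x_{t_0}-\varpi_\beta$ is dominant, with stabilizer $\{1,s_\beta\}$. Translation to $x$ kills $M[t_0]$, whose character is an alternating sum over $W_L$. So it kills $K[t_0]$, and therefore $a_{ws_\beta}=-a_w$.

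It follows that the polynomial
$$F(x)=|W_L|^{-1}\sum_wa_w\,d(wx)h(wx)$$
is $W_L$-skew. It is homogeneous of degree $\deg d+1$. Thus it is $d$ times a $W_L$-invariant linear form, so $F=\eta\,d\,h$ for a constant $\eta$.

For $t\in t_0+\mathbb Z_{\ge0}$, translation to $x_t$ is an equivalence taking $M[t_0]$ to $M[t]$. It therefore takes $K[t_0]$ to $K[t]$. By (4.2) and (4.3),
$$k(t)=F(x_t)=\eta t .$$
Now $\eta=k(t_0+1)-k(t_0)$ is an integer. By (4.1) and Lemma 4.1, $\eta\in\{0,1,2\}$.

*Step 2: $\eta\ne1$.* Suppose $\eta=1$. Then $t_0=k(t_0)$ is an integer, and $\mathbb C[\mathfrak u]$ has semi-invariants of weights $-t_0\varpi$ and $-(t_0+1)\varpi$. So $\varpi$ lies in the root lattice.

The fundamental weights moved by $-w_0$ occur in types $A_n$, $D_{2n+1}$ and $E_6$, and none of them lies in the root lattice. Hence $w_0\varpi=-\varpi$. Lemma 4.4 now gives $k(t_0)=2t_0$, a contradiction.

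*Step 3: descent to all $t$.* There is a surjection $V_\varpi^*\otimes M[t+1]\to M[t]$, adjoint to $\iota$. By §2.1, it maps $V_\varpi^*\otimes S[t+1]$ onto $S[t]$.

Suppose $\eta=0$. The module $K[t]$ is a quotient of $V_\varpi^*\otimes K[t+1]$, so its Gelfand–Kirillov dimension is at most that of $K[t+1]$. Descending induction gives type I.

Suppose $\eta=2$. By (4.1) and Lemma 4.1, $S[t]\cong M[-t]$ for $t\geq t_0$. Also $2t=k(t)\in\mathbb Z$ for these $t$. Now let $t>0$ and assume $S[t+1]\cong M[-t-1]$. All weights $\xi$ of $V_\varpi^*$ satisfy $h(\xi)\le1$, so all weights $\xi$ of $S[t]$ satisfy $h(\xi+\rho)\le-t$. Thus $r(t)\ge2t$, and $S[t]\cong M[-t]$. For $t\le0$, the module $M[t]$ is simple. This gives type II. ∎

**Corollary 4.6.** *Let $t,t'$ lie in the same class. There are bimodule maps as follows.*

*In type I,*
$$\mathcal L(M[t'],M[t])\cong\mathcal L(M^-[t'],M^-[t]).$$
*In type II,*
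$$\mathcal L(M[t'],M[t])\hookrightarrow\mathcal L(M[-|t'|],M[-|t|])\cong\mathcal L(M^-[-|t'|],M^-[-|t|]).$$

*Proof.* In type II, use (2.1), the self-duality of simple modules, and Lemma 4.2(1),(2).

In type I, we first show that (2.1) is surjective. A map $V\otimes S[t']\to M[t]$ gives, by pushout, an extension
$$0\to M[t]\to X\to V\otimes K[t']\to0.$$
It suffices to split this extension.

The support of $\operatorname{gr}K[t']$ has codimension at least two, so $\operatorname{Ext}^1_{\mathbb C[\mathfrak u]}(\operatorname{gr}K[t'],\mathbb C[\mathfrak u])=0$. A filtered free resolution then gives $\operatorname{Ext}^1_{U^-}(K[t'],U^-)=0$. Over $U^-$, the module $V\otimes K[t']$ is an iterated extension of copies of $K[t']$. So our extension splits over $U^-$.

The complement to $M[t]$ is the $U^-$-torsion submodule $X_{\rm tor}$. It is $\mathfrak g$-stable, because the action map $\mathfrak g\otimes X_{\rm tor}\to X$ is $U^-$-linear and has torsion source. This proves surjectivity.

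Apply this result with $t,t'$ exchanged, and dualize. Passing to simple quotients then gives an isomorphism
$$\mathcal L(M[t']^\vee,M[t]^\vee)\cong\mathcal L(S[t'],S[t]).$$
Lemma 4.2(1),(2) finishes the proof. ∎

## 5. Proof of Theorem A

Now $P$ is arbitrary. For a wall $H$, apply §4 to the derived group of $G_H$ and the parabolic cut out by $P$. Write $\varpi_H$ for its fundamental weight, viewed in the span of the roots of $G_H$. Define $t_H(\nu)$ by
$$\nu\in t_H(\nu)\varpi_H+H.$$
Then $t_H(\Lambda)\subset\mathbb Z$ and $\sigma_H\nu=\nu-2t_H(\nu)\varpi_H$.

By Lemma 4.1 and Proposition 4.5, the following are equivalent, with $t=t_H(\nu)$:

- $\nu\to\sigma_H\nu$ is an elementary step;
- $t>0$ and its class is of type II;
- $k(t)\neq0$.

### 5.1 Part 2

Let $M^1\supset\dots\supset M^j$ be the nonzero proper Jantzen submodules of $M[t]$. By (2.3), (2.4), (4.2) and (4.3),
$$\sum_{i=1}^jk(M^i)=jt-\sum_\alpha d(s_\alpha x_t)h(s_\alpha x_t)=\sum_\alpha n_\alpha\,h(\alpha)\,d(\rho_L-n_\alpha\alpha).$$
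Here $\alpha$ runs over the elements of $\Psi(\nu)$ orthogonal to $H$.

Since $M^j=S[t]$, (4.1) shows that the left side is nonzero exactly when $k(t)\ne0$. Finally, $(\alpha,\rho_P)=h(\alpha)(\varpi_H,\rho_P)$ and $(\varpi_H,\rho_P)>0$. This proves part 2.

### 5.2 Induction and bimodules

**Lemma 5.1.** *Let $\mathfrak q=\mathfrak m\oplus\mathfrak n$ be a parabolic subalgebra. There is a left exact functor $\mathsf F$ on $U(\mathfrak m)$-bimodules such that*
$$\operatorname{Hom}_{\mathfrak g}(\operatorname{Ind}_{\mathfrak q}^{\mathfrak g}X',\operatorname{Ind}_{\mathfrak q}^{\mathfrak g}X)\cong\mathsf F(\mathcal L(X',X))$$
*whenever the centre of $\mathfrak m$ acts by characters on the $\mathfrak m$-modules $X'$ and $X$.*

*Proof.* Let $\mathcal U=U(\mathfrak g)/U(\mathfrak g)\mathfrak n\cong U(\mathfrak n^-)\otimes U(\mathfrak m)$. Put
$$\mathsf F(B)=(\mathcal U\otimes_{U(\mathfrak m)}B)^{\mathfrak q}.$$
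Here $y\in\mathfrak q$, with projection $\bar y\in\mathfrak m$, acts by $a\otimes b\mapsto ya\otimes b-a\otimes b\bar y$. The functor is left exact because $\mathcal U$ is free over $U(\mathfrak m)$.

The Hom space in the statement is $\operatorname{Hom}_{\mathfrak q}(X',U(\mathfrak n^-)\otimes X)$, and $\mathsf F(\mathcal L(X',X))$ embeds in it. Conversely, any element of this Hom space takes values in $V\otimes X$, where $V$ is a single eigenspace in $U(\mathfrak n^-)$ for the centre of $\mathfrak m$. This $V$ is a finite-dimensional $\mathfrak m$-module. So the components of the map are $\operatorname{ad}\mathfrak m$-finite, as required. ∎

### 5.3 Crossing walls

If there is a nonzero map $M_P[\nu']\to M_P[\nu]$, then $\nu-\nu'\in\Lambda$. We may therefore fix a coset $\Xi\in\mathfrak a^*/\Lambda$ and work inside it.

We now let $P$ vary over the parabolics with Levi subgroup $L$. They correspond to the chambers cut out by the walls in $\mathfrak a^*_{\mathbb R}$. Write $\nu'\preceq_P\nu$ if $M_P[\nu']$ embeds in $M_P[\nu]$. This is a partial order on $\Xi$.

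Call a wall $H$ *active* if the class containing $t_H(\Xi)$ is of type II. This does not depend on $P$. Indeed, a Chevalley involution exchanges the two parabolics of $G_H$ with Levi subgroup $L$, and type II classes are stable under negation.

Let $H$ be active. For $\nu\in\Xi$, the weight $2t_H(\nu)\varpi_H$ lies in the root lattice, because $M[-|t|]\subset M[|t|]$. Thus $\sigma_H\Xi=\Xi$.

Also, $\rho_L+t\varpi_H$ and $\rho_L-t\varpi_H$ are conjugate under the Weyl group of $G_H$ for infinitely many $t$. One element $w$ works for two values of $t$, so $w\varpi_H=-\varpi_H$. This $w$ normalizes $L$ and acts on $\mathfrak a^*$ as $\sigma_H$.

By transport of structure, $\sigma_H$ permutes the active walls. Hence the active walls are exactly the mirrors of a finite reflection group $W_\Xi$, whose elements are induced by $N_G(L)$. Since $t_H(\Xi)$ is real for active $H$, this group fixes the imaginary parts of the elements of $\Xi$.

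Suppose that $P$ and $P'$ are adjacent across a wall $H$. Their Lie algebras lie in a parabolic $\mathfrak q$ with Levi factor $\mathfrak g_H$. The modules $M_P[\nu]$ and $M_{P'}[\nu]$ are induced over $\mathfrak q$ from $M[t_H(\nu)]$ and $M^-[t_H(\nu)]$, respectively. The centre of $\mathfrak g_H$ acts on both by the same character, which does not change when $\nu$ is replaced by $\sigma_H\nu$.

We can therefore apply Lemma 5.1 to Corollary 4.6. This gives two rules.

**(a)** If $H$ is not active, then $\preceq_P$ and $\preceq_{P'}$ coincide.

**(b)** If $H$ is active, let $\nu^-$ and $\nu^+$ be the elements of $\{\nu,\sigma_H\nu\}$ with $t_H\le0$ and $t_H\ge0$. Then
$$\nu'\preceq_P\nu\ \Longrightarrow\ \nu'^-\preceq_P\nu^-\ \Longleftrightarrow\ \nu'^-\preceq_{P'}\nu^- .$$

By (a), the order $\preceq_P$ depends only on the chamber $C$ of $W_\Xi$ that contains the chamber of $P$. Denote it by $\preceq_C$. Conjugation by $N_G(L)$ gives
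$$\nu'\preceq_C\nu\iff w\nu'\preceq_{wC}w\nu\qquad(w\in W_\Xi).\tag{5.1}$$

Fix $C$ and write $\preceq$ for $\preceq_C$. For any wall $H$ of $C$, we may compute $\preceq$ using a parabolic whose chamber lies in $C$ and has a face on $H$. Inducing the embedding $M[-|t|]\subset M[|t|]$ gives
$$\nu^-\preceq\nu^+.\tag{5.2}$$
Combining (b) with (5.1) for $w=\sigma_H$ gives
$$\nu'\preceq\nu\ \Longrightarrow\ \nu'^-\preceq\nu^-\ \text{ and }\ \nu'^+\preceq\nu^+.\tag{5.3}$$

### 5.4 Comparable weights lie in one orbit

Suppose $\nu'\preceq\nu$. Apply the operations $+$ to both weights, each time using a wall of $C$ for which one of them has $t_H<0$. Each step increases $(\operatorname{Re}(\nu+\nu'),\rho_P)$, so the process ends. By (5.3), we obtain $\omega'\preceq_C\omega$ for the dominant elements $\omega',\omega$ of the two $W_\Xi$-orbits.

Using the operations $-$ instead gives $w_C\omega'\preceq_Cw_C\omega$, where $w_C$ is the longest element of $W_\Xi$. By (5.1), $\omega'\preceq_{-C}\omega$.

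The chamber of $P^-$ lies in $-C$. Hence $\omega-\omega'$ is both a sum of roots in $\Phi_P$ and a sum of roots in $-\Phi_P$. So $\omega=\omega'$.

### 5.5 Identifying the order

Write $\nu'\le\nu$ if $\nu'$ is obtained from $\nu$ by elementary steps. These are the steps $\nu\to\sigma_{H'}\nu$ with $H'$ active and $t_{H'}(\nu)>0$.

The order $\le$ satisfies (5.2) by definition. It also satisfies (5.3), which we need only check for a single step $\nu'=\sigma_{H'}\nu<\nu$. If $H'=H$, then $\nu'^\pm=\nu^\pm$. Otherwise $\sigma_H\nu'<\sigma_H\nu$ as well, because the simple reflection $\sigma_H$ permutes the positive roots of $W_\Xi$ other than its own. The two inequalities $\nu'<\nu$ and $\sigma_H\nu'<\sigma_H\nu$ imply (5.3).

On a single orbit, there is only one partial order satisfying (5.2) and (5.3). To see this, we determine the relation $\nu'\preceq\nu$ by induction on the number of active walls $H'$ with $t_{H'}(\nu)>0$.

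If this number is zero, then $\nu$ is antidominant. It is then the least element of its orbit, by (5.2). So $\nu'\preceq\nu$ holds only for $\nu'=\nu$.

Otherwise, choose a wall $H$ of $C$ with $\nu=\nu^+\ne\nu^-$. Then
$$\nu'\preceq\nu\iff\nu'^-\preceq\nu^- .$$
The forward implication is (5.3). Conversely, (5.2) and (5.3) give $\nu'\preceq\nu'^+\preceq\nu^+=\nu$. The number attached to $\nu^-$ is one smaller, which completes the induction.

Together with §5.4, this shows that $\preceq$ and $\le$ coincide. A chain of elementary steps gives a composition of injective maps, and the Hom space has dimension at most one by (2.1). This proves part 1 and completes the proof of Theorem A. ∎

**Example.** Take $G=Sp_{2n}$ with $n\geq3$, $L=GL_1^{\,n-1}\times Sp_2$, and $\Xi=\mathbb Z^{n-1}$. The walls $\nu_i=\pm\nu_j$ are active. For a wall $\nu_i=0$ and an integer $t\ge2$, the sum in §5.1 is
$$(t-1)t-(t+1)t+2t=0,$$
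so that wall is not active. The homomorphisms are therefore governed by the Bruhat order of type $D_{n-1}$, although $N_G(L)/L$ has type $B_{n-1}$.
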